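\documentclass{llncs}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\prv}{\mathrm{prev}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Approximating Total Tardiness in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We give faster algorithms for ordering $n$ jobs on a single machine so as to minimize their total tardiness. Our main result is a randomized approximation scheme that finds a $(1+\eps)$-approximate schedule in $\tilde O(n/\eps^{10})$ time. The fastest earlier scheme [Koulamas, 2009] takes $O(n^5\log n+n^5/\eps)$ time. We also give a deterministic exact algorithm that takes $O(n^3P)$ time, where $P$ is the total processing time. This improves the $O(n^4P)$ bound of Lawler from 1977.

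\medskip

The approximation scheme rests on describing a schedule by the number of overdue jobs at each moment. We round this function with the help of a random sample of time points. The resulting schedule is nearly optimal, and it can be assembled from a family of only $\tilde O(n)$ subproblems for any fixed $\eps$.
\end{abstract}

\section{Introduction}

A set of $n$ jobs has to be processed, one at a time, on a machine that is available from time $0$. Job $j$ has a \emph{processing time} $p_j$ and a \emph{due date} $d_j$. If it is completed at time $C_j$, its \emph{tardiness} is $\max\{0,C_j-d_j\}$. The \emph{total tardiness problem}, denoted $1||\sum T_j$, asks for an order of the jobs that minimizes the sum of these values. It is one of the basic problems of scheduling theory, and has been studied at least since the 1960s~\cite{Emmons69}. Koulamas~\cite{Koulamas10} surveys the literature.

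In 1977, Lawler~\cite{Lawler77} solved the problem in $O(n^4P)$ time, where $P=\sum_j p_j$. Du and Leung~\cite{DuLeung90} later proved that it is NP-hard. By scaling the input of his algorithm, Lawler~\cite{Lawler82} obtained a fully polynomial approximation scheme, which computes a $(1+\eps)$-approximation in $O(n^7/\eps)$ time. Kovalyov~\cite{Kovalyov95} reduced the time to $O(n^6\log n+n^6/\eps)$, and Koulamas~\cite{Koulamas09} to $O(n^5\log n+n^5/\eps)$. To our knowledge, these remain the best worst-case bounds for exact pseudo-polynomial algorithms and for fully polynomial approximation schemes. In particular, the $O(n^4P)$ bound is still the one quoted when the problem is used as a subroutine~\cite{ArancibiaSoto26}. Faster algorithms are known for special cases~\cite{LazarevWerner09}. There are also many fast heuristics, but the leading ones have approximation ratios that grow with $n$~\cite{DellaCroce04}.

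For other objectives, such as the total processing time of the tardy jobs, the classical dynamic programs have recently been sped up~\cite{BFHSW22,BHKS26}. For more general objectives, including weighted tardiness, approximation algorithms have been obtained by treating scheduling as a covering problem~\cite{ARW25,BansalPruhs14,CMSV17,HMW18}. We use this point of view as well.

\paragraph{\bf Contribution.}
Our main result is a randomized fully polynomial approximation scheme for total tardiness that runs in $\tilde O(n/\eps^{10})$ time\footnote{Throughout, $\tilde O(\cdot)$ suppresses factors polynomial in $\log(n/\eps)$.} (Section~\ref{sec:scheme}). The dependence on $n$ is optimal up to logarithmic factors. The dependence on $\eps$ is worse than in~\cite{Koulamas09}: ignoring logarithms, our bound is the smaller one when $\eps>n^{-4/9}$.

We also give a deterministic exact algorithm that runs in $O(n^3P)$ time (Section~\ref{sec:exact}). It comes from the observation that one of the four parameters of Lawler's dynamic program can be eliminated.

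The approximation scheme needs more. Call a job \emph{overdue} from its due date until its completion. Total tardiness is the integral of the number of overdue jobs, and once this number is prescribed for every moment, a greedy rule decides which jobs should be overdue. We show that the number can be increased slightly, so that it takes few distinct values and changes only at suitably sampled times (Section~\ref{sec:structure}). The sampled times play a role similar to that of the portals of Arora~\cite{Arora98}. Each subproblem of the resulting schedule splits into two halves, and each half has one fixed endpoint and only $\tilde O(1/\eps^2)$ choices for the other.

This gives a dynamic program with a near-linear number of entries. Each entry is a function of the starting time, and the recursion can have depth $n$, so rounding these functions at every step would be too inaccurate. The fixed endpoints allow us to write long stretches of the recursion as products of small matrices, which we evaluate in a balanced order.

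\section{Preliminaries and Our Results}\label{sec:prelim}

We first recall the earlier algorithms, and then set up the description of schedules that both of our algorithms use. Table~\ref{table} lists the old and new bounds.

In the input, processing times are positive integers and due dates are integers. We may assume that $0\le d_j\le P$. Indeed, lowering a due date to $P$ changes nothing, and raising a negative due date to $0$ subtracts the same amount from the value of every schedule. We write $\OPT$ for the optimal value and assume $0<\eps\le 1$. Arithmetic on integers of $O(\log(nP/\eps))$ bits takes constant time.

Number the jobs so that $p_1\le p_2\le\dots\le p_n$. Job $j$ is \emph{larger} than job $k$ if $j>k$. For a set $S$ of jobs let $p(S)=\sum_{j\in S}p_j$, and define
\[
S(a,b,k)=\{\,j\le k \;:\; a<d_j\le b\,\}.
\]
Intervals such as $(a,b]$ are always intervals of integers.

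\medskip
\noindent{\bf The exact algorithm of~\cite{Lawler77}.} {\em An optimal schedule can be found in $O(n^4P)$ time.}

\medskip
\noindent Lawler showed that in some optimal schedule the largest job separates the others according to their due dates. Applied recursively, this produces only job sets of the form $S(a,b,k)$. There are $O(n^3)$ such sets, each has $O(P)$ possible starting times, and there are $O(n)$ positions to try for the largest job.

\medskip
\noindent{\bf The approximation scheme of~\cite{Koulamas09}.} {\em A schedule of total tardiness at most $(1+\eps)\OPT$ can be found in $O(n^5\log n+n^5/\eps)$ time.}

\begin{table}[h]\small
\centering
\begin{tabular}{|l|l|l|l|}
\hline
guarantee & running time & algorithm & \\ \hline\hline
exact & $O(n^4P)$ & deterministic & Lawler~\cite{Lawler77}\\ \hline
exact & $O(n^3P)$ & deterministic & Theorem~\ref{thm:exact}\\ \hline\hline
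$1+\eps$ & $O(n^7/\eps)$ & deterministic & Lawler~\cite{Lawler82}\\ \hline
$1+\eps$ & $O(n^6\log n+n^6/\eps)$ & deterministic & Kovalyov~\cite{Kovalyov95}\\ \hline
$1+\eps$ & $O(n^5\log n+n^5/\eps)$ & deterministic & Koulamas~\cite{Koulamas09}\\ \hline
$1+\eps$ & $\tilde O(n/\eps^{10})$ & randomized & Theorem~\ref{thm:scheme}\\ \hline
\end{tabular}
\medskip
\caption{Algorithms for total tardiness on a single machine.}
\label{table}
\end{table}

\paragraph{\bf Deadlines.}
In the rest of this section the machine may start at any time $y$, and processing times may be any positive numbers. Due dates remain integers. An \emph{assignment} gives each job $j$ an integer \emph{deadline} $r_j\ge d_j$. Its \emph{cost} is $\sum_j(r_j-d_j)$. It is \emph{feasible} if
\[
y+p(\{j: r_j\le t\})\le t\qquad\text{for all } t\in\{r_1,\dots,r_n\}.
\]
If an assignment is feasible, then processing the jobs by nondecreasing deadline, with ties broken arbitrarily, meets all deadlines. The total tardiness of this schedule is at most the cost. Conversely, every schedule gives the feasible assignment $r_j=\max\{d_j,\lceil C_j\rceil\}$. For integer data, the minimum cost therefore equals the minimum total tardiness.

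A job is \emph{overdue} at $t$ if $d_j\le t<r_j$. The \emph{profile} of an assignment maps each integer $t$ to the number of jobs overdue at $t$. The cost is the sum of the profile over all $t$.

\paragraph{\bf The greedy assignment.}
A \emph{capacity function} $m$ maps integers to nonnegative integers and has finite support. Given $m$, sweep over time and maintain a set $Q(t)$, which is empty before the first due date. At time $t$, let $Q(t)$ consist of the $m(t)$ largest jobs of
\[
Q(t-1)\cup\{j: d_j=t\},
\]
or of all these jobs if there are fewer. The remaining jobs are \emph{discarded} and receive deadline $t$. We call the result the \emph{greedy assignment} of $m$. Its overdue jobs at $t$ are exactly those of $Q(t)$. The number $N_k(t)$ of jobs in $Q(t)$ that are larger than $k$ satisfies
\begin{equation}\label{eq:count}
N_k(t)=\min\bigl\{\,m(t),\;N_k(t-1)+|\{j>k: d_j=t\}|\,\bigr\},
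\end{equation}
and a job larger than $k$ is discarded at $t$ exactly when the second term exceeds the first.

\begin{lemma}\label{lem:greedy}
Suppose that $m$ is pointwise at least the profile of some feasible assignment. Then the greedy assignment of $m$ is feasible, and its cost is at most $\sum_t m(t)$.
\end{lemma}
\begin{proof}
The cost is $\sum_t|Q(t)|\le\sum_t m(t)$. Let $Q^*(t)$ be the set of jobs overdue at $t$ in the given feasible assignment, and let $N^*_k(t)$ count those larger than $k$. Then $N^*_k(t)$ is at most $m(t)$, and at most $N^*_k(t-1)+|\{j>k:d_j=t\}|$. By~\eqref{eq:count} and induction on $t$, we have $N_k(t)\ge N^*_k(t)$ for all $k$ and $t$. With $p_0=0$ this gives
\[
p(Q(t))=\sum_{k=0}^{n-1}(p_{k+1}-p_k)N_k(t)\;\ge\;\sum_{k=0}^{n-1}(p_{k+1}-p_k)N^*_k(t)=p(Q^*(t)).
\]
The jobs with deadline at most $t$ are the jobs due by $t$ that are not overdue at $t$. For every $t$, their total processing time is thus no larger in the greedy assignment than in the given one. Feasibility follows.
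\qed\end{proof}

\section{A Faster Exact Algorithm}\label{sec:exact}

\begin{theorem}\label{thm:exact}
An optimal schedule can be found deterministically in $O(nD^2P)$ time, where $D\le n$ is the number of distinct due dates.
\end{theorem}

For a set $S$ of jobs and an integer $e$, let $\opt(S,e)$ be the minimum total tardiness of $S$ when it is processed without idle time and \emph{ends} at time $e$. The starting time $e-p(S)$ is allowed to be negative. We will only compute the values
\[
G(a,e,k)=\opt(S(a,e,k),\,e),
\]
in which one parameter serves both as the ending time and as the upper limit on the due dates.

We use Lawler's decomposition together with the known restriction on the position of the largest job~\cite{Lawler77,PottsVW82}. It follows quickly from Lemma~\ref{lem:greedy}.

\begin{lemma}[\cite{Lawler77,PottsVW82}]\label{lem:lawler}
Let $k$ be the largest job of $S$. Some schedule attaining $\opt(S,e)$ has the following property. If $C$ is the completion time of $k$ and $z=\max\{d_k,C\}$, then a job $j\ne k$ precedes $k$ if and only if $d_j\le z$.
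\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:greedy} to the profile of an optimal assignment for $S$. The greedy assignment $r$ is then optimal. When $k$ is discarded, so is every smaller job that is present. Hence $r_j\le r_k$ if and only if $d_j\le r_k$. Order the jobs by deadline, with $k$ last among those of deadline $r_k$. The tardiness of each job $j$ is at most $r_j-d_j$, and equality holds because $r$ is optimal. In particular $r_k=z$.
\qed\end{proof}

The jobs after $k$ form a subproblem of the required type. The jobs before $k$ end at $C-p_k$ but may be due as late as $z$. The next lemma converts them into a subproblem of the required type too.

\begin{lemma}\label{lem:trim}
For every $k$ and all integers $e\le b$ there is an integer $\varphi=\varphi(b,e,k)\le e$ such that
\[
\opt(S(a,b,k),e)=G(a,\varphi,k)\qquad\text{for all } a\ge -1.
\]
It can be computed in $O(D)$ time from the values $p(S(-1,t,k))$ at the due dates $t$.
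\end{lemma}
\begin{proof}
If $j\in S$ and $d_j>e$, then $\opt(S,e)=\opt(S\setminus\{j\},e-p_j)$. Indeed, moving $j$ to the end delays no other job, and $j$ is on time there.

Set $e'=e$ and scan $S(-1,b,k)$ by nonincreasing due date. While the current job $j$ has $d_j>e'$, remove it and decrease $e'$ by $p_j$. Let $\varphi$ be the final value of $e'$. All removed jobs are due after $\varphi$, and all other jobs of $S(-1,b,k)$ are due by $\varphi$. Jobs with equal due dates are removed together, so the scan takes $O(D)$ time.

If all removed jobs are due after $a$, the identity above reduces $S(a,b,k)$ with ending time $e$ to $S(a,\varphi,k)$ with ending time $\varphi$. Otherwise $\varphi<a$, so $G(a,\varphi,k)=0$. In this case the scan begins by removing all of $S(a,b,k)$, so the left-hand side is $0$ as well.
\qed\end{proof}

We can now prove Theorem~\ref{thm:exact}. We have $G(a,e,k)=0$ if $k=0$ or $e<0$, and $G(a,e,k)=G(a,e,k-1)$ if $d_k\notin(a,e]$. Suppose that $d_k\in(a,e]$. Call an integer $C$ \emph{admissible} if, with $z=\max\{d_k,C\}$,
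\[
C+p(S(z,e,k-1))=e .
\]
Then $a<z\le e$, and the sets $S(a,z,k-1)$, $\{k\}$, $S(z,e,k-1)$ partition $S(a,e,k)$. When they are processed in this order, they end at $C-p_k$, $C$ and $e$. By Lemma~\ref{lem:lawler}, some optimal schedule has this form. Lemma~\ref{lem:trim} now gives
\[
G(a,e,k)=\min_{C\text{ admissible}}\Bigl\{G\bigl(a,\varphi(z,C-p_k,k-1),k-1\bigr)+(z-d_k)+G(z,e,k-1)\Bigr\}.
\]
The optimum of the whole instance is $G(-1,\varphi(P,P,n),n)$.

The first argument of $G$ can be rounded down to a due date or to $-1$, so the table has $O(nDP)$ entries. We tabulate this rounding and the sums $p(S(-1,t,k))$ in $O(nP)$ time. For fixed $e$ and $k$ there are at most $D+1$ different sets $S(z,e,k-1)$. Each gives one value of $C$, which is tested in constant time. The value of $\varphi$ in the recurrence depends only on $k$ and $C\in[-P,P]$, so all these values can be tabulated in $O(nDP)$ time. Each entry of $G$ then takes $O(D)$ time. Following the minimizers, and placing the jobs removed in Lemma~\ref{lem:trim} at the end of their subproblems, recovers a schedule. This proves Theorem~\ref{thm:exact}.

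\section{The Structure of a Near-Optimal Assignment}\label{sec:structure}

In this section we construct a near-optimal assignment whose subproblems have few possible endpoints. The assignment is used only in the analysis.

Let $H\ge\max\{n,2\}$ be a power of two. An instance has \emph{horizon} $H$ if its due dates are positive integers, its starting time is some $y_0\le 0$, and it has a minimum-cost feasible assignment in which all deadlines are at most $H$. Processing times may be positive rationals. We consider such an instance for now. At the end of Section~\ref{sec:scheme} we reduce the general case to horizon $H=O(n^3/\eps)$.

\paragraph{\bf Sampled times and rounded values.}
A \emph{dyadic interval} is an interval $(i2^h,(i+1)2^h]\subseteq(0,H]$. For each dyadic interval $J$, let $Z_J$ consist of
\[
g=\lceil (8/\eps)\ln(2H^7)\rceil
\]
independent uniformly random points of $J$. For $x\in[0,H]$ define the set of \emph{anchors} of $x$ by
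\[
A(x)=\{0,x,H\}\;\cup\;\bigcup\,\{Z_J : J\text{ is dyadic and at distance less than }|J|\text{ from }x\}.
\]
At most three intervals of each length contribute. So $|A(x)|\le\alpha$, where $\alpha=3g(\log_2H+1)+3=O(\eps^{-1}\log^2H)$.

A \emph{run} of a set $X\subseteq(0,H)$ is a maximal nonempty interval $(u,v)\subseteq X$. We call $X$ \emph{anchored} if for every run $(u,v)$ and every $x\in(u,v)$, both $u$ and $v$ belong to $A(x)$.

For $0<\gamma\le1$ let $\Gamma_\gamma=\{0\}\cup\{\lfloor(1+\gamma)^i\rfloor: i\ge0\}$. Rounding a nonnegative integer up to $\Gamma_\gamma$ multiplies it by at most $1+\gamma$. Let $V=\Gamma_\eps\cap[0,2H]$, so that $|V|=O(\eps^{-1}\log H)$.

\begin{lemma}\label{lem:smooth}
For every outcome of the sampling there is a capacity function $m$, with values in $V$ and support in $(0,H)$, such that its greedy assignment is feasible and $\{t:m(t)>h\}$ is anchored for every $h\ge0$. With probability at least $1-H^{-3}$, the cost of this assignment is at most $(1+\eps)^2$ times the minimum.
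\end{lemma}
\begin{proof}
The set $(0,H)$ is anchored. The intersection of two anchored sets is anchored, because each endpoint of one of its runs is an endpoint of the enclosing run in one of the two sets. Hence every $X\subseteq(0,H)$ has a smallest anchored superset $\cl(X)$, and $X\subseteq X'$ implies $\cl(X)\subseteq\cl(X')$.

We first show that for a fixed $X$,
\begin{equation}\label{eq:closure}
|\cl(X)|\le(1+\eps)|X|\qquad\text{with probability at least }1-H^{-4}.
\end{equation}
Consider a dyadic interval $J$ and an interval $B\subseteq J$ with $|B\setminus X|>\eps|J|/8$. The probability that $Z_J$ misses $B\setminus X$ is at most $e^{-\eps g/8}\le1/(2H^7)$. There are at most $2H^3$ such pairs, so with probability at least $1-H^{-4}$ there is no miss. Assume that this is the case.

Mark the points $0$ and $H$, and repeat the following step as long as possible. Take consecutive marked points $u<v$, a dyadic interval $J$ with $|J|\ge v-u-1$, and a point $z\in Z_J\cap(u,v)$ outside $X$, and mark $z$. Such a point $z$ belongs to $A(x)$ for all $x\in(u,v)$. Thus the unmarked points always form an anchored superset of $X$.

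When the process stops, consider a run $B$ of unmarked points. Let $2^h$ be the power of two in $[|B|,2|B|)$. At most two dyadic intervals $J$ of length $2^h$ meet $B$, and their samples avoid $B\setminus X$. Therefore $|B\setminus X|\le2\cdot\eps2^h/8\le\eps|B|/2$, which implies $|B|\le(1+\eps)|B\cap X|$. Summing over the runs proves~\eqref{eq:closure}.

Now fix, independently of the sampling, a minimum-cost feasible assignment with deadlines at most $H$. Let $m^*$ be its profile and let $X_h=\{t:m^*(t)\ge h\}\subseteq(0,H)$ for $h=1,\dots,n$. Let $m'(t)$ be the number of sets $\cl(X_h)$ that contain $t$. These sets are nested, so $\{t:m'(t)\ge h\}=\cl(X_h)$. Obtain $m$ by rounding $m'$ up to $V$. Each set $\{t:m(t)>h\}$ is empty or is one of the sets $\cl(X_i)$, so it is anchored. Since $m\ge m^*$, Lemma~\ref{lem:greedy} shows that the greedy assignment is feasible. Finally, with probability at least $1-nH^{-4}\ge1-H^{-3}$, inequality~\eqref{eq:closure} holds for all $X_h$, and then
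\[
\sum_t m(t)\le(1+\eps)\sum_h|\cl(X_h)|\le(1+\eps)^2\sum_h|X_h|=(1+\eps)^2\sum_t m^*(t).
\]
\qed\end{proof}

From now on $m$ is the function of Lemma~\ref{lem:smooth}, and $r_j$, $Q(t)$, $N_k(t)$ refer to its greedy assignment. We use the anchors through the following two consequences of the lemma, which hold for $0\le u\le x\le v\le H$:
\begin{align}
m(t)>m(u)\ \text{ for all }t\in(u,x]\quad&\Longrightarrow\quad u\in A(x),\label{eq:left}\\
m(t)>m(v)\ \text{ for all }t\in[x,v)\quad&\Longrightarrow\quad v\in A(x).\label{eq:right}
\end{align}
When the interval is empty, the conclusion holds because $x\in A(x)$.

\paragraph{\bf Cuts and windows.}
For $0\le k\le n$, the \emph{$k$-cuts} are $0$, $H$, and the deadlines of the jobs larger than $k$. A \emph{$k$-window} is an interval $(a,b]$ between two consecutive $k$-cuts $a<b$. A time $t$ is \emph{$k$-full} if $N_k(t)=m(t)$. Let $Y(t)=y_0+p(\{j:r_j\le t\})$. By feasibility and $y_0\le0$, we have $Y(t)\le t$ for all $t\ge0$.

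\begin{proposition}\label{prop:full}
The following hold.
\begin{enumerate}
\item[(a)] Every $k$-cut is $k$-full. For $k\ge1$, the time $r_k$ is $k$-full, and every $k$-full time is $(k-1)$-full.
\item[(b)] If $t$ is $k$-full and $j\le k$, then $r_j\le t$ if and only if $d_j\le t$.
\item[(c)] If $u$ is $k$-full, $t\ge u$, and $(u,t]$ contains no $k$-cut, then $N_k(t)=m(u)+|\{j>k:u<d_j\le t\}|$. If in addition $t$ is $k$-full, then $Y(t)=Y(u)+p(S(u,t,k))$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $m(0)=m(H)=0$. When a job $j\ge k$ is discarded at $t$, the set $Q(t)$ consists of $m(t)$ jobs larger than $j$. Together with $N_k\le N_{k-1}\le m$, this gives (a). At a $k$-full time no job $j\le k$ is overdue, which is (b). The first part of (c) follows from~\eqref{eq:count}. For the second part, no job larger than $k$ has its deadline in $(u,t]$. By (b), the other jobs with deadline in $(u,t]$ are those of $S(u,t,k)$.
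\qed\end{proof}

\paragraph{\bf Splitting a window.}
The \emph{home} of a nonempty interval $(a,b]\subseteq(0,H]$ is the smallest dyadic interval $I=(\ell,\ell']$ that contains it. The \emph{center} of $I$ is $c=\ell+\lfloor|I|/2\rfloor$. Minimality of $I$ gives $a\le c<b$.

A \emph{pivot} is a triple $\pi=(I,z,\mu)$, where $I=(\ell,\ell']$ is a dyadic interval containing at least one due date, $z\in A(c)\cap[\ell,c]$ for its center $c$, and $\mu\in V$. The number $\mu$ is a guess for $m(z)$.

\begin{lemma}\label{lem:pivot}
Let $(a,b]$ be a $k$-window and let $c$ be the center of its home. There is a $k$-full time $z\in A(c)\cap[a,c]$ such that no job larger than $k$ is due in $(a,z]$.
\end{lemma}
\begin{proof}
Let $z$ be the last time in $[a,c]$ with $m(z)\le m(a)$. By Proposition~\ref{prop:full}(c),
\[
m(a)+|\{j>k:a<d_j\le z\}|=N_k(z)\le m(z)\le m(a).
\]
Hence no job larger than $k$ is due in $(a,z]$, and $N_k(z)=m(z)=m(a)$. Since $m(t)>m(z)$ on $(z,c]$, we get $z\in A(c)$ from~\eqref{eq:left}.
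\qed\end{proof}

We next define the candidates for the two ends of a window. Fix a pivot $\pi=(I,z,\mu)$ with $I=(\ell,\ell']$, and fix $k$. Let $K$ be the multiset of those due dates in $I$ that belong to jobs larger than $k$. Let $\prv$ be the largest element of $K\cup\{\ell\}$ that is at most $z$. For an integer $h$, let $\nxt(h)$ be the smallest $t\in[z,\ell']$ such that more than $h$ elements of $K$ lie in $(z,t]$, or $\ell'$ if there is no such $t$. Define
\[
\mathcal L(\pi,k)=A(\prv)\cap[\ell,z],\qquad
\mathcal R(\pi,k)=\bigcup_{\nu\in V}A(\nxt(\nu-\mu))\cap(z,\ell'].
\]
These sets are defined without reference to $m$. Their sizes, and the number of pivots with a given $I$, are at most
\[
w=\alpha|V|=O(\eps^{-2}\log^3H).
\]

\begin{lemma}\label{lem:candidates}
Let $\pi=(I,z,m(z))$ be a pivot with $I=(\ell,\ell']$, and suppose that $z$ is $k$-full.
\begin{enumerate}
\item[(i)] Let $a$ be the last $k$-cut with $a\le z$. If $a\ge\ell$ and no job larger than $k$ is due in $(a,z]$, then $a\in\mathcal L(\pi,k)$.
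\item[(ii)] Let $b$ be the first $k$-cut with $b>z$. If $b\le\ell'$, then $b\in\mathcal R(\pi,k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $x=\prv$. The assumptions give $\ell\le x\le a$. If $x=a$ we are done. Otherwise $0<a<H$, so some job $j>k$ is discarded at $a$. The $m(a)+1$ jobs of $Q(a)\cup\{j\}$ are larger than $k$ and are due by $a$. By the definition of $x$, they are all due by $x$. They therefore belong to $Q(t)$ for every $t\in[x,a)$. Thus $m(t)>m(a)$ on $[x,a)$, and $a\in A(x)$ by~\eqref{eq:right}.

(ii) If $b=H$, then $b$ belongs to every set of anchors. Otherwise a job larger than $k$ is discarded at $b$. Let $\nu=m(b)\in V$, and let $\kappa(t)$ be the number of elements of $K$ in $(z,t]$. By Proposition~\ref{prop:full}(c), $N_k(t)=m(z)+\kappa(t)$ for $t\in[z,b)$. By~\eqref{eq:count}, $m(z)+\kappa(b)>\nu$. Hence $x=\nxt(\nu-m(z))$ satisfies $x\le b$, and $m(t)\ge N_k(t)>\nu$ for all $t\in[x,b)$. Again~\eqref{eq:right} gives $b\in A(x)$.
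\qed\end{proof}

\section{A Near-Linear Time Approximation Scheme}\label{sec:scheme}

In this section we prove our main result.

\begin{theorem}\label{thm:scheme}
There is a randomized algorithm that runs in $\tilde O(n/\eps^{10})$ time and outputs a schedule whose total tardiness is at most $(1+\eps)\OPT$ with probability at least $1-1/n^2$.
\end{theorem}

We first give a dynamic program for instances of horizon $H$, then show how to evaluate it approximately, and finally remove the assumption on the horizon.

\paragraph{\bf The dynamic program.}
Let $0\le a\le b\le H$ and let $y$ be a real number. A \emph{solution of $(a,b,k;y)$} gives each job $j\in S(a,b,k)$ a deadline $\rho_j\in[d_j,b]$ such that
\[
y+p(\{j\in S(a,b,k):\rho_j\le t\})\le t\qquad\text{for all }t\in[a,b).
\]
Its cost is $\sum_j(\rho_j-d_j)$. A solution of $(0,H,n;y_0)$ is a feasible assignment: the condition at $t=H$ holds automatically, because some feasible assignment has all deadlines at most $H$.

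We define a value $F(a,b,k;y)$ for every such subproblem. For each pivot $\pi=(I,z,\mu)$ we also define values $L_\pi(a,k;y)$ and $R_\pi(b,k;y)$, which correspond to the subproblems $(a,z,k;y)$ and $(z,b,k;y)$. They are $\infty$ unless $a\in\mathcal L(\pi,k)$ and $b\in\mathcal R(\pi,k)$, respectively. A minimum over an empty set is $\infty$.

If $S(a,b,k)=\emptyset$, then $F(a,b,k;y)$ is $0$ when $a=b$ or $y\le a$, and is $\infty$ otherwise. If $S(a,b,k)\ne\emptyset$, let $I$ be the home of $(a,b]$ and put
\begin{equation}\label{eq:F}
F(a,b,k;y)=\min_{\pi=(I,z,\mu),\ z\ge a}\Bigl\{L_\pi(a,k;y)+R_\pi\bigl(b,k;\,y+p(S(a,z,k))\bigr)\Bigr\}.
\end{equation}
For $a\in\mathcal L(\pi,0)$ put $L_\pi(a,0;y)=F(a,z,0;y)$. For $k\ge1$ and $a\in\mathcal L(\pi,k)$ put $L_\pi(a,k;y)=L_\pi(a,k-1;y)$ if $d_k\notin(a,z]$, and otherwise
\begin{equation}\label{eq:L}
L_\pi(a,k;y)=\min_{r\in[d_k,z]}\Bigl\{F(a,r,k-1;y)+(r-d_k)+L_\pi\bigl(r,k-1;\,y+p(S(a,r,k))\bigr)\Bigr\}.
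\end{equation}
For $b\in\mathcal R(\pi,0)$ put $R_\pi(b,0;y)=F(z,b,0;y)$. For $k\ge1$ and $b\in\mathcal R(\pi,k)$ put $R_\pi(b,k;y)=R_\pi(b,k-1;y)$ if $d_k\notin(z,b]$, and otherwise
\begin{equation}\label{eq:R}
R_\pi(b,k;y)=\min_{r\in[d_k,b]}\Bigl\{R_\pi(r,k-1;y)+(r-d_k)+F\bigl(r,b,k-1;\,y+p(S(z,r,k))\bigr)\Bigr\}.
\end{equation}
At most $w$ values of $r$ can give finite terms in~\eqref{eq:L} or~\eqref{eq:R}.

\begin{lemma}\label{lem:dp}
Every way of making the choices in~\eqref{eq:F}--\eqref{eq:R} that leads to a finite value yields a solution of that cost, in which job $k$ receives the chosen $r$ as its deadline. Moreover, $F(0,H,n;y_0)$ is at most the cost of the greedy assignment of $m$.
\end{lemma}
\begin{proof}
Each recurrence splits an interval at a point, $z$ or $r$, and joins solutions of the two sides. In~\eqref{eq:L} and~\eqref{eq:R} it also gives job $k$ this point as its deadline. At a time before the split point, only jobs of the left side can have reached their deadlines. From the split point on, all jobs due by that point have reached their deadlines, and their processing time has been added to the starting time of the right side. So the joined solution satisfies all its constraints, and the first claim follows by induction.

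For the second claim let $\cost(a,b,k)=\sum_{j\in S(a,b,k)}(r_j-d_j)$. We prove three statements by induction on $k$.
\begin{enumerate}
\item[(i)] Under the hypotheses of Lemma~\ref{lem:candidates}(i), $L_\pi(a,k;Y(a))\le\cost(a,z,k)$.
\item[(ii)] Under the hypotheses of Lemma~\ref{lem:candidates}(ii), $R_\pi(b,k;Y(z))\le\cost(z,b,k)$.
\item[(iii)] For every $k$-window $(a,b]$, $F(a,b,k;Y(a))\le\cost(a,b,k)$.
\end{enumerate}
In (i) and (ii), Lemma~\ref{lem:candidates} guarantees that $a$ and $b$ are candidates, so the recurrences apply. For $k=0$ all three statements follow from $Y(t)\le t$. Let $k\ge1$, and recall that a $k$-full time is $(k-1)$-full.

For (i), both $a$ and $z$ are $k$-full. By Proposition~\ref{prop:full}(b), $r_k\in(a,z]$ if and only if $d_k\in(a,z]$. If neither lies in this interval, the hypotheses hold for $k-1$ with the same $a$, and we are done. Otherwise choose $r=r_k$ in~\eqref{eq:L}. Then $(a,r]$ is a $(k-1)$-window. Also, $r$ is the last $(k-1)$-cut that is at most $z$, and no job larger than $k-1$ is due in $(r,z]$. Proposition~\ref{prop:full}(a,c) gives $Y(r)=Y(a)+p(S(a,r,k))$. By induction, the chosen term is at most
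\[
\cost(a,r,k-1)+(r_k-d_k)+\cost(r,z,k-1)=\cost(a,z,k).
\]

For (ii), similarly $r_k\in(z,b]$ if and only if $d_k\in(z,b]$. If neither lies in this interval, the hypotheses hold for $k-1$ with the same $b$. Otherwise choose $r=r_k$ in~\eqref{eq:R}. Then $r$ is the first $(k-1)$-cut after $z$, so the first summand is at most $\cost(z,r,k-1)$. If $r=b$, the last summand is $0$. If $r<b$, then $(r,b]$ is a $(k-1)$-window and $Y(r)=Y(z)+p(S(z,r,k))$, so the last summand is at most $\cost(r,b,k-1)$. In both cases the total is at most $\cost(z,b,k)$.

For (iii), the case $S(a,b,k)=\emptyset$ follows from $Y(a)\le a$. Otherwise let $I$ be the home of $(a,b]$ and take $z$ from Lemma~\ref{lem:pivot}. Then $(I,z,m(z))$ is a pivot that satisfies the hypotheses of both (i) and (ii), and $Y(z)=Y(a)+p(S(a,z,k))$. Substituting it in~\eqref{eq:F} proves (iii).

Since $(0,H]$ is an $n$-window, the second claim is a special case of (iii).
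\qed\end{proof}

\paragraph{\bf Step functions and their products.}
As a function of $y$, each of $F$, $L_\pi$ and $R_\pi$ is a \emph{step function}. By this we mean a function
\[
f(y)=\min\{v_i: y\le\theta_i\}
\]
given by a finite list of pairs $(\theta_i,v_i)$, where $v_i$ is a nonnegative integer and $\theta_i$ is a real number or $+\infty$. Sums, minima and shifts of step functions are computed by scanning the sorted lists.

We keep the lists short by rounding all values up to $\Gamma_\eta$, for a parameter $\eta$ fixed below, and keeping only the largest $\theta_i$ for each value. This is a standard device, and so is combining the rounded functions in a balanced order; see~\cite{Chan18,Halman14}. Let $\sigma$ be an upper bound on the length of a rounded list. We say that $\tilde f$ approximates $f$ \emph{with $q$ roundings} if $f\le\tilde f\le(1+\eta)^qf$. Sums, minima and shifts preserve this relation, and rounding increases $q$ by one.

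For matrices of step functions define
\[
(M\otimes M')[i,j](y)=\min_h\,\{M[i,h](y)+M'[h,j](y)\}.
\]
This product is associative. If all dimensions are at most $w$, it can be computed in $O(w^3\sigma)$ time at the price of one rounding: we round each sum, and taking minima creates no new values. The next lemma is the usual tree computation of prefix products~\cite{LadnerFischer80}.

\begin{lemma}\label{lem:prefix}
Let $v_i=M_i\otimes v_{i-1}$ for $i=1,\dots,s$, where the $v_i$ are vectors and all dimensions are at most $w$. Suppose that $v_0$ and the matrices $M_i$ are given with $q$ roundings. Then all $v_i$ can be computed with $q+2\lceil\log_2s\rceil+1$ roundings in $O(sw^3\sigma)$ time.
\end{lemma}
\begin{proof}
Build a balanced binary tree over $1,\dots,s$. Going upwards, compute $M_j\otimes\dots\otimes M_i$ for each node with leaves $i,\dots,j$. These products have at most $q+\lceil\log_2s\rceil$ roundings. Going downwards, give each such node the vector $v_{i-1}$. A node passes its vector unchanged to its left child, and multiplies it by the product of the left child before passing it to the right child. At leaf $i$, one more multiplication gives $v_i$. The downward pass adds at most $\lceil\log_2s\rceil+1$ roundings, and there are $O(s)$ products in total.
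\qed\end{proof}

\paragraph{\bf Evaluating the dynamic program.}

\begin{lemma}\label{lem:horizon}
For an instance of horizon $H$, one can compute a feasible assignment in $n\eps^{-10}\log^{O(1)}(H/\eps)$ time. With probability at least $1-H^{-3}$, its cost is at most $(1+\eps)^3$ times the minimum.
\end{lemma}
\begin{proof}
Fix a pivot $\pi=(I,z,\mu)$. Let $k_1<\dots<k_s$ be the jobs due in $I$, and let $k_0=0$. If $d_k\notin I$, then the candidate sets and the functions $L_\pi$, $R_\pi$ are the same for $k$ and $k-1$. So it suffices to compute them for $k_0,\dots,k_s$.

Let $v_i$ be the vector of functions $R_\pi(b,k_i;\cdot)$, indexed by $b\in\mathcal R(\pi,k_i)$. In~\eqref{eq:R}, the argument $y$ of $R_\pi$ is the same on both sides. Hence $v_i=M_i\otimes v_{i-1}$, where for $k=k_i$,
\[
M_i[b,r](y)=
\begin{cases}
(r-d_k)+F\bigl(r,b,k-1;\,y+p(S(z,r,k))\bigr)&\text{if }z<d_k\le r\le b,\\
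0&\text{if }d_k\notin(z,b]\text{ and }r=b,\\
\infty&\text{otherwise.}
\end{cases}
\]
For $L_\pi$ we change the variable from the starting time $y$ to the ending time $e=y+p(S(a,z,k))$. This is the same on both sides of~\eqref{eq:L}, since
\[
p(S(a,r,k))+p(S(r,z,k-1))=p(S(a,z,k))\qquad\text{for }a<d_k\le r\le z.
\]
It is also unchanged when $d_k\notin(a,z]$. As functions of $e$, the vectors of values $L_\pi(a,k_i;\cdot)$ thus satisfy a recurrence of the same form, with matrices
\[
M'_i[a,r](e)=
\begin{cases}
(r-d_k)+F\bigl(a,r,k-1;\,e-p(S(a,z,k))\bigr)&\text{if }a<d_k\le r\le z,\\
0&\text{if }d_k\notin(a,z]\text{ and }r=a,\\
\infty&\text{otherwise.}
\end{cases}
\]

\smallskip\noindent\emph{Order of evaluation.}
We process the pivots by increasing $|I|$, and for the same $I$ by decreasing $z$. For each pivot we build the matrices, evaluating their entries by~\eqref{eq:F} or by the base case, and then apply Lemma~\ref{lem:prefix} twice.

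The entries refer only to pivots that have already been processed. An entry of $M'_i$ involves an interval $(a,r]$ with $r\le z\le c$, where $c$ is the center of $I$, so its home is a proper subinterval of $I$. An entry of $M_i$ involves an interval $(r,b]\subseteq I$ with $r>z$. If its home is $I$, then~\eqref{eq:F} uses only pivots $(I,z',\mu')$ with $z'\ge r>z$.

\smallskip\noindent\emph{Accuracy.}
By the same argument, along a chain of dependent pivots either $I$ shrinks, or $I$ stays and $z$ increases. Such a chain has at most $\alpha(\log_2H+1)$ pivots. Each pivot adds two roundings for the matrix entries and at most $2\log_2H+1$ in Lemma~\ref{lem:prefix}. So $F(0,H,n;\cdot)$ is obtained with at most
\[
\Delta=\alpha(\log_2H+1)(2\log_2H+3)+1=O(\eps^{-1}\log^4H)
\]
roundings. Put $\eta=\eps/(2\Delta)$, so that $(1+\eta)^\Delta\le1+\eps$. A finite exact matrix entry is at most $nH$, and a product involves at most $n$ matrices. All finite computed values are therefore at most $2H^3$, and we can take $\sigma=O(\eta^{-1}\log H)=O(\eps^{-2}\log^5H)$.

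By Lemmas~\ref{lem:smooth} and~\ref{lem:dp}, the computed value at $y_0$ is always finite. With probability at least $1-H^{-3}$ it is at most $(1+\eps)^3$ times the minimum cost. To recover an assignment, let every pair $(\theta,v)$ point to the at most two pairs from which it was formed. A pair of a matrix entry that contains the term $r-d_k$ also records $(k,r)$. A search from the pair that determines the final value collects the deadlines. By Lemma~\ref{lem:dp} they form a feasible assignment, whose cost is at most the computed value.

\smallskip\noindent\emph{Running time.}
We ignore factors $\log^{O(1)}(H/\eps)$. Each sum $p(S(a,b,k))$ is a query to a two-dimensional range tree~\cite{Bentley80} on the points $(d_j,j)$. A sample $Z_J$ is drawn when it is first needed and is then kept in a search tree. The values $\prv$ and $\nxt(h)$ are found by binary search with range counting queries, so a candidate set takes $O(w)$ time to list.

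Each due date lies in $\log_2H+1$ dyadic intervals, and each of these has at most $w$ pivots. So there are $O(nw)$ matrices. Each has at most $w^2$ entries, and an entry is a minimum over at most $w$ pivots, which takes $O(w\sigma)$ time. Lemma~\ref{lem:prefix} also takes $O(w^3\sigma)$ time per matrix. The total is $O(nw^4\sigma)$, which is $n\eps^{-10}$ up to the ignored factors.
\qed\end{proof}

\paragraph{\bf Reducing the horizon.}
It remains to derive Theorem~\ref{thm:scheme} from Lemma~\ref{lem:horizon}. We start with the estimate used by Lawler~\cite{Lawler82}. Let $T$ be the maximum tardiness of a job when the jobs are ordered by due date. This order minimizes the maximum tardiness~\cite{Jackson55}, so $T\le\OPT\le nT$. If $T=0$ we output this order.

Otherwise let $\delta=T/\lceil n/\eps\rceil$, so that $n\delta\le\eps\,\OPT$. Replace $p_j$ by $p_j/\delta$ and $d_j$ by $\lfloor d_j/\delta\rfloor+1$. The new processing times are not rounded; they are rationals with common denominator $T$. An optimal schedule gives a feasible assignment for the new instance of cost at most $\OPT/\delta+n$, and hence at most
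\[
U=n\lceil n/\eps\rceil+n.
\]
Conversely, a schedule of total tardiness $x$ in the new instance has total tardiness at most $\delta(x+n)$ in the original one.

Sort the jobs by their new due dates, and split them into groups wherever two consecutive due dates differ by more than $U$. Regard each group as a separate instance, whose starting time is the total processing time of the earlier groups. In a minimum-cost assignment for all jobs, no deadline exceeds its due date by more than $U$. So all deadlines of a group are smaller than the first due date of the next group. This has two consequences. First, the restriction of the assignment to each group is feasible, and so the minimum costs of the groups sum to at most $\OPT/\delta+n$. Second, the starting time of each group is at most its first due date minus one. For the first group this holds because all new due dates are positive.

Translate each group in time so that its first due date is $1$. Its starting time is then at most $0$, and all deadlines in its minimum-cost assignments are at most $1+nU$. It therefore has horizon $H$, where $H=O(n^3/\eps)$ is the smallest power of two greater than $nU$.

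Apply Lemma~\ref{lem:horizon} to every group, order each group by the deadlines found, and concatenate the groups. This takes $\tilde O(n/\eps^{10})$ time in total. With probability at least $1-nH^{-3}\ge1-1/n^2$, the cost bound of the lemma holds for all groups. The total tardiness of the resulting schedule in the original instance is then at most
\[
\delta\Bigl((1+\eps)^3(\OPT/\delta+n)+n\Bigr)\le\bigl((1+\eps)^4+\eps\bigr)\OPT\le(1+16\eps)\OPT .
\]
Running the algorithm with $\eps/16$ in place of $\eps$ proves Theorem~\ref{thm:scheme}.

\end{document}
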